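# The Erdős–Wintner theorem for two shifted primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a_1,a_2$ be distinct non-zero integers and let $f_1,f_2$ be arbitrary real additive functions. We give a necessary and sufficient condition for $f_1(p+a_1)+f_2(p+a_2)$ to have a limiting distribution over the primes. Such criteria were known for one shift of the primes and for two shifts of the integers. The new ingredient is that binary correlations of multiplicative functions are almost unaffected when the variable is sifted, up to a very high level. We prove this by viewing the sieve as a random sparsification of a divisibility graph.

**Keywords:** additive functions, shifted primes, Erdős–Wintner theorem, concentration, correlations of multiplicative functions.

**2020 Mathematics Subject Classification:** 11N60, 11K65, 11N36, 11N37.

## 1. Introduction and statement of results

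By the theorem of Erdős and Wintner [4], three series over the primes decide whether a real additive function has a limiting distribution. The sufficiency half is robust: Tenenbaum and Verwee [24] made it effective, including on the integers with a prescribed number of prime factors. The necessity half is much harder to carry over to other sequences, because nothing is assumed about the function at large primes.

Two extensions of the full criterion are classical. The first concerns $f(p+1)$. Kátai [12] proved sufficiency, and the question of necessity, raised by Erdős and Kubilius (see [13]), was settled by Hildebrand [9]. Elliott [1] later obtained the sharp concentration bound. The second concerns two shifts of the integers: Hildebrand [8] treated $f(n+1)-f(n)$, and Elliott [2] treated sums of two different functions.

We prove the theorem in which both difficulties are present. The product $(p+a_1)(p+a_2)$ has size $x^2$, so the Bombieri–Vinogradov theorem reaches only its fourth root. The recent asymptotic formulae on shifted primes [10], [14] concern a single multiplicative function. To our knowledge, the converse theorem for two shifts has remained open.

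Fix distinct non-zero integers $a_1,a_2$, on which all implied constants may depend. The letters $p,\ell$ denote primes, $v_\ell$ is the $\ell$-adic valuation, and $\log_2=\log\log$. Terms involving a function at a non-positive integer are omitted. Given real additive functions $f_1,f_2$, put
$$F(n):=f_1(n+a_1)+f_2(n+a_2).$$
For additive $h$, write $h^*(\ell):=h(\ell)$ if $|h(\ell)|\le1$, and $h^*(\ell):=0$ otherwise.

**Theorem 1.1.** *The values $F(p)$ have a limiting distribution over the primes if, and only if, there is a real $c$ such that, with $h_1:=f_1-c\log$ and $h_2:=f_2+c\log$, the three series*
$$\sum_\ell\frac{\min(1,h_1(\ell)^2)}{\ell},\qquad \sum_\ell\frac{\min(1,h_2(\ell)^2)}{\ell},\qquad\sum_\ell\frac{h_1^*(\ell)+h_2^*(\ell)}{\ell}\tag{1.1}$$
*converge. The limit is then the law of $\sum_\ell Z_\ell$, where*
$$Z_\ell:=h_1\big(\ell^{v_\ell(n_\ell+a_1)}\big)+h_2\big(\ell^{v_\ell(n_\ell+a_2)}\big)\tag{1.2}$$
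*and the $n_\ell$ are independent and uniform on $\mathbb Z_\ell^\times$. This law is continuous if, and only if, $\sum1/\ell$ diverges over the primes with $(h_1(\ell),h_2(\ell))\ne(0,0)$.*

As a consequence, the characterisations of the logarithm due to Erdős [3] and Wirsing [26] need only be tested next to primes.

**Corollary 1.2.** *Let $f$ be real and additive. If $f(p+2)-f(p+1)$ is bounded on a set of primes of relative density one, then $f=c\log+O(1)$ for some $c$. If it tends to $0$ along such a set, then $f=c\log$.*

The necessity in Theorem 1.1 comes from a stronger statement, which corresponds to Erdős's theorem on finitely distributed functions [3]. Define
$$Q_{\mathbb P}(x):=\sup_{y}\frac1{\pi(x)}\sum_{\substack{p\le x\\ y<F(p)\le y+1}}1,\qquad Q_{\mathbb N}(x):=\sup_{y}\frac1{x}\sum_{\substack{n\le x\\ y<F(n)\le y+1}}1.$$

**Theorem 1.3.** *Either there are real numbers $c_1,c_2$ such that*
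$$\sum_\ell\frac{\min\{1,(f_j(\ell)-c_j\log \ell)^2\}}{\ell}<\infty\qquad(j=1,2),\tag{1.3}$$
*or*
$$\lim_{X\to\infty}\frac1{\log_2X}\int_3^XQ_{\mathbb P}(x)\frac{dx}{x\log x}=0.\tag{1.4}$$

The alternatives are exclusive, since under (1.3) the values $F(p)$ converge in law after centring (Lemma 3.2).

Our method also gives a general result on correlations. Put
$$\Lambda_z(n):=\prod_{\ell\le z}\theta_\ell(n),\qquad \theta_\ell(n):=\frac{\mathbf 1_{\ell\nmid n}}{1-1/\ell},\qquad z_x:=\exp\big(e^{-130\sqrt{\log_2x}}\log x\big).$$

**Theorem 1.4.** *Uniformly for multiplicative functions $g_1,g_2$ of modulus at most $1$ and for $3\le w\le z\le z_x$,*
$$\frac1x\sum_{n\le x}\{\Lambda_z(n)-\Lambda_w(n)\}\,g_1(n+a_1)g_2(n+a_2)\ll e^{-6\sqrt{\log_2w}}.$$

*Remarks.* (i) Let $\lambda$ be Liouville's function. The two-point Chowla conjecture in fixed progressions is proved in the preprints [17], [10]. Combining it with Theorem 1.4 for large fixed $w$ gives, uniformly for $2\le z\le z_x$,
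$$\sum_{\substack{n\le x\\ \ell\mid n\Rightarrow \ell>z}}\lambda(n+a_1)\lambda(n+a_2)=o\Big(\frac x{\log z}\Big).$$
For $z=z_x$, the set of summation is larger than the set of primes only by a factor $\exp O(\sqrt{\log_2x})$. We do not obtain this estimate over the primes themselves, and our method does not treat three shifts.

(ii) Those preprints are not used in the proofs below. The one recent result we need is the correlation estimate of Tao and Teräväinen [22], stated as Lemma 4.1.

## 2. The key argument

The link between primes and integers is the following inequality, which holds at every scale.

**Theorem 2.1.** *Uniformly for real additive $f_1,f_2$ and $x\ge3$,*
$$Q_{\mathbb P}(x)\ll e^{172\sqrt{\log_2x}}\,Q_{\mathbb N}(x)+e^{-6\sqrt{\log_2x}}.$$

Multiplication by $q$ turns the pair $(n+a_1,n+a_2)$ into an edge of a graph on the integers. This device is due to Tao [21]. Such graphs have been studied through traces in [7], [19] and, with very large degrees, in [18]. We need no expansion property of the graph, only that its degrees are large. Sifting $n$ then deletes edges almost at random, and random deletion nearly preserves the normalised adjacency matrix, a principle familiar from random graphs [16]. We use it in the following form.

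**Lemma 2.2** (Tropp [25, Cor. 1.3]). *Let $(\Delta_i)$ be a finite martingale difference sequence of complex $N\times N$ matrices. Suppose that, almost surely, $\|\Delta_i\|\le B$ and both $\sum_i\mathbb E_{i-1}\Delta_i\Delta_i^*$ and $\sum_i\mathbb E_{i-1}\Delta_i^*\Delta_i$ have operator norm at most $\sigma^2$. Then*
$$\mathbb P\Big(\Big\|\sum_i\Delta_i\Big\|\ge t\Big)\le2N\exp\Big(-\frac{t^2/2}{\sigma^2+Bt/3}\Big).$$

The next lemma is a version of Brun's pure sieve.

**Lemma 2.3.** *Let $z$ be large and let $b_1,\dots,b_k$ be integers. Let $\Phi(n)$ have modulus at most $1$ and depend only on the numbers $\min\{2,v_\ell(n+b_i)\}$ with $\ell\le z$, $i\le k$. For any integer $m\ge30k\log_2z$, the mean of $\Phi$ over $Y$ consecutive integers differs from its mean over a period by $O(e^{-m}+z^{4m}/Y)$.*

*Proof.* Regard $\Phi$ as a function of the array of valuations, extended by $0$ to arrays that do not occur. For a set $T$ of primes $\le z$, let $\Phi_T$ be obtained by replacing the valuations at primes outside $T$ by $0$. Put $\Phi^S:=\sum_{T\subset S}(-1)^{|S\smallsetminus T|}\Phi_T$. Then $\Phi=\sum_S\Phi^S$ and $|\Phi^S|\le2^{|S|}$. Moreover, $\Phi^S(n)=0$ unless every prime of $S$ divides $\prod_i(n+b_i)$.

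Let $r(n)$ be the number of primes $\ell\le z$ dividing this product. We claim that
$$\Big|\Phi(n)-\sum_{|S|<m}\Phi^S(n)\Big|\le3^m\binom{r(n)}m.$$
The left side vanishes if $r(n)<m$. Otherwise it is at most $1+\sum_{i<m}2^i\binom {r(n)}i$, and $\binom ri\le\binom rm\binom mi$ for $i\le m\le r$.

The truncated sum and the majorant are each sums of at most $z^m$ functions bounded by $3^m$ and of period at most $z^{2m}$. Their interval means therefore differ from their full means by $O(z^{4m}/Y)$. The full mean of the majorant is at most $(3k\sum_{\ell\le z}1/\ell)^m/m!\le e^{-m}$. ∎

For large $z$, set
$$L:=\log z,\quad \xi:=\sqrt{\log L},\quad P:=L^{3e^{40\xi}},\quad J:=\lceil e^\xi\rceil,\quad H=H(z):=\lceil P^J\rceil.$$
Then $e^{41\xi}\le\log H\le e^{42\xi}$. Let $\mathcal P$ be the set of primes in $(L^3,P]$, so that $\sum_{\ell\in\mathcal P}1/\ell=40\xi+o(1)$. Let $\omega_{\mathcal P}(n)$ count the prime divisors of $n$ in $\mathcal P$, and put
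$$\mathcal G:=\{n:\ \omega_{\mathcal P}(n+a_j)\ge20\xi\ \ (j=1,2)\}.$$

**Proposition 2.4.** *Let $H\le w\le z$ and $\log x\ge e^{130\xi}L$. For all multiplicative $g_1,g_2$ of modulus $1$,*
$$S:=\frac1x\sum_{\substack{n\le x\\ n\in\mathcal G}}\{\Lambda_z(n)-\Lambda_w(n)\}g_1(n+a_1)g_2(n+a_2)\ll\frac1L.$$

*Proof.* Denote the summand by $G(n)$, so that $G(n)\ll L$. Let $\mathcal Q$ be the set of products of $J$ distinct primes from $\mathcal P$. All its elements are at most $H$. Put
$$V:=\sum_{q\in\mathcal Q}\frac1q,\qquad d(u):=\sum_{q\in\mathcal Q,\ q\mid u}1=\binom{\omega_{\mathcal P}(u)}J.$$
Call $(s,q)$ *admissible* if $q\in\mathcal Q$ and $s=qn$, where $n\in\mathcal G$ and $q$ is coprime to $(n+a_1)(n+a_2)$. With $m_0:=\lceil20\xi\rceil$, every admissible pair satisfies
$$d(s+a_jq)\ge\binom{J+m_0}{m_0}\ge\Big(\frac J{m_0}\Big)^{m_0}\ge L^{19}\qquad(j=1,2).\tag{2.1}$$

*Reduction to matrices.* For fixed $q\in\mathcal Q$, coprimality fails for $O(Jx/L^3)$ integers $n\le x$. Hence $S=x^{-1}\sum_s G(s/q)+O(1/L)$, the sum being over $s\le qx$ with $(s,q)$ admissible.

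Let $Y:=\lfloor\sqrt x\rfloor$ and $I_i:=(iY,(i+1)Y]$. Consider the blocks $(U,U+H]$ with $U\in I_i\cap\mathbb Z$, $i\ge1$ and $(i+1)Y\le qx$. Apart from $O(Y)$ exceptional values of $s$, they cover each $s\le qx$ exactly $H$ times and cover no other $s$. Averaging over $q$ with weights $1/(qV)$, we obtain
$$S=\sum_{1\le i\le Hx/Y}\frac1{\max(x,iY)}\sum_{U\in I_i}\frac{T_U}{HV}+O\Big(\frac1L\Big),\tag{2.2}$$
where
$$T_U:=\sum_{\substack{(s,q)\ \mathrm{admissible}\\U<s\le U+H}}\gamma_i(q)G(s/q),\qquad\gamma_i(q):=\frac{\max(x,iY)}{qx}\mathbf 1_{(i+1)Y\le qx}\in[0,1].$$

Fix $i$, and let $a:=\max|a_j|$ and $N:=(2a+1)H$. We define $N\times N$ matrices $A$ and $M=M_U$, indexed by $u,v\in(U-aH,U+(a+1)H]$. If $(u,v)=(s+a_1q,s+a_2q)$ for a pair occurring in $T_U$, put
$$A(u,v):=\frac{\gamma_i(q)\overline{g_1(q)g_2(q)}\,\Lambda_w(s/q)}{\sqrt{d(u)d(v)}},\qquad M(u,v):=A(u,v)\Big(\prod_{w<\ell\le z}\theta_\ell(s)-1\Big).$$
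All other entries are $0$. The pair $(s,q)$ is determined by $(u,v)$, because $a_1\ne a_2$. By multiplicativity, and since $q\le w$,
$$T_U=\sum_{u,v}M(u,v)\sqrt{d(u)}\,g_1(u)\sqrt{d(v)}\,g_2(v).$$
As $\sum_ud(u)\le2NV$, this gives $T_U\ll HV\|M_U\|$. In (2.2) we have $\sum_iY/\max(x,iY)\ll\log H\le L$. It therefore suffices to prove that
$$\frac1Y\sum_{U\in I_i}\|M_U\|\ll L^{-3}.\tag{2.3}$$

From now on we measure indices from $U$. The position of an entry determines $q$ and $s-U$. Its value depends only on the valuations of $s,u,v$ at primes $\ell\le z$, truncated at $2$. For $A$, only primes $\ell\le w$ are involved.

*The random model.* Let $U$ be uniform modulo $\prod_{\ell\le z}\ell^2$. Condition on its components at primes $\le w$, which fixes $A$, and reveal the other components in increasing order.

For $w<\ell\le z$, let $A_\ell$ have entries $A(u,v)\prod_{w<\ell'<\ell}\theta_{\ell'}(s)$. These are $O\big(L/\sqrt{d(u)d(v)}\big)$. Row $u$ has at most $d(u)$ non-zero entries, because they correspond to distinct divisors $q$ of $u$. The same holds for columns. Schur's test with weights $\sqrt d$ gives
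$$\|A_\ell\|\ll L,\qquad\text{and likewise}\qquad\|M\|\ll L.$$

Write $A_\ell=\sum_{r=1}^HA_{\ell,r}$, where $A_{\ell,r}$ retains the entries with $s=U+r$. Since $a_1a_2\ne0$, each row and each column of $A_{\ell,r}$ has at most one non-zero entry. Thus $\|A_{\ell,r}\|\ll L^{-18}$ by (2.1). Telescoping the product in the definition of $M$ gives
$$M=\sum_{w<\ell\le z}\Delta_\ell,\qquad\Delta_\ell:=\frac\ell{\ell-1}\Big(\frac{A_\ell}\ell-W_\ell\Big),\qquad W_\ell:=\sum_{r=1}^H\mathbf 1_{\ell\mid U+r}A_{\ell,r}.$$
Because $\ell>H$, the events $\ell\mid U+r$ are disjoint, and each has conditional probability $1/\ell$. So the $\Delta_\ell$ are martingale differences. They satisfy $\|\Delta_\ell\|\ll L/H+L^{-18}\ll L^{-18}$ and, in the order of Hermitian matrices,
$$\mathbb E(\Delta_\ell\Delta_\ell^*\mid\text{past})\preceq\frac4\ell\sum_rA_{\ell,r}A_{\ell,r}^*.$$
The last sum is a diagonal matrix with entries $\sum_v|A_\ell(u,v)|^2\ll L^{-17}$, by (2.1). The same argument applies to $\Delta_\ell^*\Delta_\ell$.

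Lemma 2.2, with $B=L^{-17}$ and $\sigma^2=L^{-16}$, now yields $\mathbb P(\|M\|\ge L^{-3})\le2Ne^{-L^9}$. Let $k:=\lceil\log H\rceil\le L$. Using $\|M\|\ll L$ on the exceptional event, we get
$$\mathbb E\operatorname{tr}(MM^*)^k\le2NL^{-6k}.$$

*Return to the interval.* The trace is a sum of $N^{2k}$ products of $2k$ entries. Each product satisfies the hypothesis of Lemma 2.3 with at most $6k$ shifts. Take $m:=\lceil(\log H)^3\rceil$. Then $m\ge180k\log_2z$, and $z^{4m}/Y\le e^{-m}$ by the assumption on $x$. Consequently
$$\frac1Y\sum_{U\in I_i}\|M_U\|^{2k}\le2NL^{-6k}+O(N^{2k}e^{-m})\ll NL^{-6k}.$$
Since $N^{1/(2k)}\ll1$, Hölder's inequality gives (2.3). ∎

*Proof of Theorem 2.1.* We may assume that $x$ is large. Take $z=z_x$ and $w=H$, so that $\sqrt{\log_2x}-O(1)\le\xi\le\sqrt{\log_2x}$.

For $\mathcal P'\subset\mathcal P$, the upper bound sieve shows that $p+a_j$ has no prime factor in $\mathcal P'$ for $O\big(\pi(x)\prod_{\ell\in\mathcal P'}(1-1/\ell)\big)$ primes $p\le x$. Averaging over all subsets $\mathcal P'$ gives
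$$\sum_{p\le x}2^{-\omega_{\mathcal P}(p+a_j)}\ll\pi(x)e^{-20\xi}.$$
As $2^{20}e^{-20}<e^{-6}$, all but $O(\pi(x)e^{-6\xi})$ primes $p\le x$ exceed $z$ and belong to $\mathcal G$.

The Fejér kernel $\mathcal K(t):=\int_{-1}^1(1-|\tau|)e^{i\tau t}d\tau$ is non-negative, is $\gg1$ on $[0,1]$, and is $\ll1/(1+t^2)$. Apply Proposition 2.4 to $g_j=e^{i\tau f_j}$ and integrate over $\tau$. The number of remaining primes with $y<F(p)\le y+1$ is then
$$\begin{aligned}&\ll\frac1L\sum_{\substack{n\le x\\n\in\mathcal G}}\Lambda_z(n)\mathcal K(F(n)-y)\le\frac1L\sum_{n\le x}\Lambda_H(n)\mathcal K(F(n)-y)+O\Big(\frac x{L^2}\Big)\\&\ll\frac xL\Big\{Q_{\mathbb N}(x)\log H+\frac1L\Big\}.\end{aligned}$$
Since $x/L\asymp\pi(x)e^{130\sqrt{\log_2x}}$ and $\log H\le e^{42\xi}$, the theorem follows. ∎

## 3. Proofs of Theorem 1.1 and Corollary 1.2

We deduce these results from Theorem 1.3. The two lemmas below do not depend on that theorem, and follow classical lines [12].

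**Lemma 3.1.** *Let $0<\varepsilon<1/2$, $x\ge x_0(\varepsilon)$ and $b(\ell)\ge0$. For $j=1,2$,*
$$\frac1{\pi(x)}\sum_{p\le x}\min\Big(1,\sum_{\ell\mid p+a_j}b(\ell)\Big)\ll\varepsilon+\frac1\varepsilon\sum_{\ell\le x}\frac{b(\ell)}\ell.$$

*Proof.* The Brun–Titchmarsh inequality handles $\ell\le x^{1-\varepsilon}$. If $p+a_j=m\ell$ with $\ell>x^{1-\varepsilon}$, then $m\le2x^\varepsilon$. For each such $m$, the sieve bounds the number of $p\le x$ by $O\big(x/\{\varphi(m)(\log x)^2\}\big)$. The sum over $m$ is $O(\varepsilon\pi(x))$. ∎

**Lemma 3.2.** *Assume (1.3). Put $h_j:=f_j-c_j\log$ and $\mu_\ell:=\{h_1^*(\ell)+h_2^*(\ell)\}/\ell$, and define $Z_\ell$ by (1.2). Let*
$$\alpha(x):=(c_1+c_2)\log x+\sum_{\ell\le x}\mu_\ell.$$
*The distribution of $F(p)-\alpha(x)$ over $p\le x$ converges to that of $(c_1+c_2)\log\Theta+\sum_\ell(Z_\ell-\mu_\ell)$, where $\Theta$ is uniform on $(0,1)$ and independent of the $Z_\ell$.*

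*Proof.* For large $\ell$, the pair of valuations in (1.2) equals each of $(1,0)$ and $(0,1)$ with probability $1/\ell$. Otherwise it is $(0,0)$, except with probability $O(\ell^{-2})$. So the series converges almost surely, by Kolmogorov's theorem.

For fixed $y$, the prime number theorem in progressions gives the required joint law of $p/x$ and of the contribution of the primes $\ell\le y$. It remains to show that
$$\sum_{\substack{\ell^\nu\|p+a_j\\ \ell>y}}h_j(\ell^\nu)-\sum_{y<\ell\le x}\frac{h_j^*(\ell)}\ell$$
tends to $0$ in probability when $x\to\infty$ and then $y\to\infty$.

An exponent $\nu\ge2$ occurs for $O(\pi(x)/y+x^{3/4})$ primes $p$. The primes $\ell>y$ with $|h_j(\ell)|>1$ are negligible by Lemma 3.1. So are the other primes $\ell>x^{1/5}$, since $\sum_{x^{1/5}<\ell\le x}|h_j^*(\ell)|/\ell\to0$ by the Cauchy–Schwarz inequality. Finally, the Bombieri–Vinogradov theorem gives
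$$\frac1{\pi(x)}\sum_{p\le x}\bigg|\sum_{y<\ell\le x^{1/5}}h_j^*(\ell)\Big(\mathbf 1_{\ell\mid p+a_j}-\frac1{\ell-1}\Big)\bigg|^2\ll\sum_{\ell>y}\frac{h_j^*(\ell)^2}\ell+o(1),$$
and replacing $\ell-1$ by $\ell$ alters the inner sum by $O(1/y)$. ∎

*Proof of Theorem 1.1.* Lemma 3.2 gives sufficiency and identifies the limit.

Conversely, suppose that $F(p)$ has a limiting distribution. Then $\liminf Q_{\mathbb P}(x)>0$, so (1.3) holds by Theorem 1.3. Both $F(p)$ and $F(p)-\alpha(x)$ now converge in law, which forces $\alpha(x)$ to converge. Since $\sum_{\ell\le x}\mu_\ell\ll\log_2x$, we get $c_1+c_2=0$, and the third series in (1.1) converges.

For large $\ell$, the mass of $Z_\ell$ outside its largest atom is $\asymp1/\ell$ if $(h_1(\ell),h_2(\ell))\ne(0,0)$, and is $O(\ell^{-2})$ otherwise. The last assertion thus follows from Lévy's continuity criterion (see [23, ch. III.4]). ∎

*Proof of Corollary 1.2.* Take $(a_1,f_1)=(2,f)$ and $(a_2,f_2)=(1,-f)$. By Theorem 1.3 there is a $c$ such that the series (1.1) converge, with $h_1=-h_2=h:=f-c\log$. Hence $F(p)$ converges in law to $\sum Z_\ell$, and this sum is almost surely bounded in modulus by some $C$.

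By independence, the diameters of the supports of the $Z_\ell$ have sum at most $2C$. The variable $Z_2$ takes all the values $-h(2^\nu)$, $\nu\ge1$. For $\ell\ge3$, the variable $Z_\ell$ takes all the values $\pm h(\ell^\nu)$. Therefore $h(2^\nu)$ is bounded and $\sum_{\ell\ge3}\sup_\nu|h(\ell^\nu)|\le C$, so $h$ is bounded.

Under the second hypothesis we may take $C=0$. Then $h(\ell^\nu)=0$ for $\ell\ge3$, whence $Z_2=0$ and $h=0$. ∎

## 4. Proof of Theorem 1.3

Theorem 2.1 loses a factor $(\log x)^{o(1)}$. It will therefore show only that the functions $e^{i\tau f_j}$ are structured for a set of $\tau$ of measure $(\log x)^{-o(1)}$. We recover the loss by descending through many scales and doubling this measure at each step. Sumsets of frequencies are a classical tool in such questions [20], and were combined with correlation estimates by Mangerel [15].

A *twist* is a function $\psi(n)=\chi(n)n^{it}$, where $\chi$ is a Dirichlet character of modulus $q$ and $t$ is real. We write $\psi^\circ$ for the twist in which $\chi$ is replaced by its primitive character. For functions of modulus at most $1$, put
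$$\mathbb D(g,\psi;x)^2:=\sum_{\ell\le x}\frac{1-\operatorname{Re}g(\ell)\overline{\psi(\ell)}}\ell.$$
We shall use the triangle inequality $\mathbb D(gg',\psi\psi';x)\le\mathbb D(g,\psi;x)+\mathbb D(g',\psi';x)$; see [6].

**Lemma 4.1** (Tao–Teräväinen). *There is an absolute $c_0>0$ with the following property. Fix $0<\varepsilon<1$, and let $g_1,g_2$ be multiplicative of modulus at most $1$. Suppose that, for $j=1$ or $j=2$, we have $\mathbb D(g_j,\psi;X)^2\ge\varepsilon\log_2X$ for all twists with $q\le(\log X)^{1/125}$ and $|t|\le X^2$. Then*
$$\frac1{\log X}\int_{\sqrt X}^X\bigg|\frac1N\sum_{N<n\le2N}g_1(n+a_1)g_2(n+a_2)\bigg|\frac{dN}N\ll(\log X)^{-c_0\varepsilon}.$$

This is the non-pretentious case of [22, Theorem 3.1], with $\mathcal L=(\log X)^\varepsilon$ and $W=1$, integrated over $N$. Its proof builds on work of Pilatte [19].

**Lemma 4.2.** *Let $X$ be large, and let $\psi$ be a twist with $\log q\le(\log X)^{3/4}$ and $\log(2+|t|)\le(\log X)^{9/8}$. If $\mathbb D(\psi,1;X)^2\le\frac15\log_2X$, then $\chi$ is principal, $|t|<1$, and*
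$$\log(1+|t|\log X)\le2\,\mathbb D(\psi,1;X)^2+O(1).$$

*Proof.* We have $\mathbb D(\psi,1;X)^2=\log_2X-\log|L(1+1/\log X-it,\chi)|+O(1)$. If $\chi$ is non-principal or $|t|\ge1$, this $L$-value is
$$\ll\log2q+\{\log(2+|t|)\}^{2/3}\ll(\log X)^{3/4}.$$
This classical bound follows from partial summation when $|t|<1$, and from the Vinogradov–Korobov estimates for the Hurwitz zeta function [5] when $|t|\ge1$. It contradicts the hypothesis. In the remaining case,
$$2\,\mathbb D(\psi,1;X)^2\ge\mathbb D(n^{it},1;X)^2=\log(1+|t|\log X)+O(1).\qquad∎$$

Given $y$, let $[g,\psi]$ denote the multiplicative function equal to $g$ at powers of primes $\le y$, and to $\psi$ at powers of larger primes.

**Lemma 4.3.** *Let $u,K$ be fixed and sufficiently large, and let $x\ge x_0(u,K)$ and $y=x^{1/u}$. For $j=1,2$, let $g_j$ be multiplicative of modulus $1$, and let $\psi_j=\chi_jn^{it_j}$, where $\chi_j$ is primitive modulo $q_j$, $\log q_j\le2(\log x)^{2/3}$ and $|t_j|\le2x^{1/5}$. If $\max_j\mathbb D(g_j,\psi_j;y)\ge K$, then*
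$$\frac1x\sum_{n\le x}\Lambda_y(n)\prod_{j=1}^2[g_j,\psi_j](n+a_j)\ll e^{-u/10}+\frac1K,$$
*with an implied constant independent of $u$ and $K$.*

*Proof.* Factor $\chi_j=\chi_{j,\ell}\chi_j^{(\ell)}$, where the first modulus is a power of $\ell$ and the second is prime to $\ell$. For $n\in\mathbb Z_\ell^\times$ and $\nu_j:=v_\ell(n+a_j)$, put
$$\phi_\ell(n):=\prod_{j=1}^2g_j(\ell^{\nu_j})\,\ell^{-i\nu_jt_j}\,\overline{\chi_j^{(\ell)}(\ell^{\nu_j})}\,\chi_{j,\ell}\Big(\frac{n+a_j}{\ell^{\nu_j}}\Big).$$
These functions have modulus $1$. On the support of $\Lambda_y$,
$$\prod_j[g_j,\psi_j](n+a_j)=(n+a_1)^{it_1}(n+a_2)^{it_2}\prod_{\ell\le y}\phi_\ell(n).$$
Discard $n\le x^{9/10}$ and divide the remaining range into intervals $I$ of length $\asymp x^{3/5}$. On each of them the first two factors vary by $o(1)$. We claim that
$$\frac1{|I|}\sum_{n\in I}\Lambda_y(n)\prod_{\ell\le y}\phi_\ell(n)=\prod_{\ell\le y}\mathbb E\phi_\ell+O(e^{-u/10}),\tag{4.1}$$
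where $\mathbb E$ is the mean over $\mathbb Z_\ell^\times$.

This is the usual Kubilius argument. Put $q_0:=6q_1q_2|a_1a_2(a_1-a_2)|$ and $k:=\lceil\log_2x\rceil$, and split $I$ into reduced classes modulo $q_0^k=x^{o(1)}$. On all but a proportion $O(2^{-k})$ of these classes, the $\phi_\ell$ with $\ell\mid q_0$ are constant. Within a class, let $d_j$ be the part of $n+a_j$ composed of primes $\ell\le y$ with $\ell\nmid q_0$. The other $\phi_\ell$ depend only on $(d_1,d_2)$.

For given coprime $d_1,d_2\le x^{1/10}$, counting the corresponding $n$ with $\Lambda_y(n)\ne0$ is a sieve problem of dimension $3$ on a progression with at least $x^{3/10}$ terms. The fundamental lemma [11, Lemma 6.3], with level $x^{1/10}$, gives the expected count with relative error $O(e^{-u/10})$. It does the same for the total number of sifted $n$ in the class. In the independent model, Rankin's method with exponent $1/\log y$ shows that $\max d_j>x^{1/10}$ has probability $O(e^{-u/10})$. By subtraction, this also holds for the sifted integers. This proves (4.1).

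It remains to bound the product. Suppose first that $q_1q_2$ has a prime factor $\ell>K^2$, and let $\ell^m$ be the larger of the conductors of $\chi_{1,\ell}$ and $\chi_{2,\ell}$. Then
$$\mathbb E\phi_\ell=\ell^{-m}\sum_{n\bmod\ell^m}\chi_{1,\ell}(n+a_1)\chi_{2,\ell}(n+a_2)+O(1/\ell).$$
If $m=1$, the sum is a Jacobi sum, and is $O(\sqrt\ell)$. If $m\ge2$, write $\chi_{j,\ell}(1+\ell^{m-1}r)=e^{2\pi ib_jr/\ell}$, where $(b_1,b_2)\not\equiv(0,0)\pmod\ell$. Averaging over $n\mapsto n+\ell^{m-1}r$ removes all $n$ except those with $\ell\mid(n+a_1)(n+a_2)$ or $\ell\mid b_1(n+a_2)+b_2(n+a_1)$. These occupy at most three classes modulo $\ell$. In both cases $\mathbb E\phi_\ell\ll\ell^{-1/2}\le1/K$, which suffices.

Otherwise $\sum_{\ell\mid q_0}1/\ell\le\log_2K+O(1)$. For $\ell\nmid q_0$ we have
$$\mathbb E\phi_\ell=1+\sum_j\frac{g_j(\ell)\overline{\psi_j(\ell)}-1}\ell+O(\ell^{-2}).$$
The product in (4.1) is therefore $\ll e^{-K^2}\log K\ll1/K$. ∎

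Write $g_{j,\tau}:=e^{i\tau f_j}$. For $\delta>0$, let $\mathcal X_\delta$ be the set of $x$ for which some real $y_x$ satisfies $|F(p)-y_x|\le1/4$ for at least $\delta\pi(x)$ primes $p\le x$. The next lemma shows that, at such a scale, structure at the largest primes forces structure at the smaller ones.

**Lemma 4.4.** *Given $\delta>0$, there are $u\ge2$, $K\ge1$, $\eta>0$ and an integer $R\ge2$ such that the following holds for all large $x\in\mathcal X_\delta$. Let $\tau_1,\dots,\tau_R\in[-2,2]$, and let $\psi_{rj}$ be twists with $\log q\le(\log x)^{2/3}$ and $|t|\le x^{1/5}$. Suppose that*
$$\sum_{x^{1/u}<\ell\le x}\frac{1-\operatorname{Re}g_{j,\tau_r}(\ell)\overline{\psi_{rj}(\ell)}}\ell\le\eta\qquad(r\le R,\ j=1,2).\tag{4.2}$$
*Then there are $r\ne s$ such that*
$$\mathbb D\big(g_{j,\tau_r-\tau_s},(\psi_{rj}\overline{\psi_{sj}})^\circ;x^{1/u}\big)\le K\qquad(j=1,2).$$

*Proof.* Let $y:=x^{1/u}$, which exceeds all the moduli. Define
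$$\Psi_r(n):=\prod_j[g_{j,\tau_r},\psi_{rj}](n+a_j),\qquad\Psi(n):=\frac1R\sum_{r\le R}e^{-i\tau_ry_x}\Psi_r(n).$$
By (4.2), we have $\sum_{y<\ell\le x}|g_{j,\tau_r}(\ell)-\psi_{rj}(\ell)|/\ell\ll\sqrt{\eta\log u}$. Only $o(\pi(x))$ of the numbers $p+a_j$ are divisible by the square of a prime $>y$. Lemma 3.1 therefore gives
$$\sum_{p\le x}|e^{i\tau_rF(p)}-\Psi_r(p)|\ll(\eta\log u)^{1/4}\pi(x).$$

When $|F(p)-y_x|\le1/4$, each $e^{i\tau_r(F(p)-y_x)}$ has real part greater than $3/4$. So if $\eta$ is small in terms of $\delta$ and $u$, the mean of $|\Psi(p)|$ over these primes is at least $1/2$. Hence
$$\frac1x\sum_{n\le x}\Lambda_y(n)|\Psi(n)|^2\gg\frac\delta u.$$

If the conclusion fails, we expand the square and apply Lemma 4.3 to the off-diagonal terms. The left side is then $\ll1/R+e^{-u/10}+1/K$. We obtain a contradiction by choosing first $u$, then $R$ and $K$, sufficiently large, and finally $\eta$ sufficiently small. ∎

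We now assume that (1.4) fails, and prove (1.3). Lebesgue measure is denoted by $|\cdot|$.

*Step 1: choice of scales.* For some $\delta>0$, the set $\mathcal X:=\mathcal X_\delta$ has upper density greater than $2\delta$ with respect to $dx/(x\log x)$. Fix $u,K,\eta,R$ as in Lemma 4.4. From here on, constants may depend on $\delta$.

Put $X_n:=\exp\{(3/2)^n\}$. Call $n$ *rich* if $\mathcal X$ occupies a proportion at least $\delta$ of $[X_n^{2/3},X_n]$ for this measure. The rich integers have upper density at least $\delta$. Thus, for arbitrarily large $N$, the interval $(N,11N/10]$ contains at least $\delta N/20$ of them. Let $X$ and $X'$ be the values of $X_n$ at the first and the last of these, so that
$$\log X\le\log X'\le(\log X)^{11/10}.$$
Using suitably spaced rich integers between them, choose $x_0>x_1>\dots>x_\rho$ in $\mathcal X\cap[X^{20},X']$ such that
$$x_{r+1}\le x_r^{1/u},\qquad\rho\ge\beta\log_2X,$$
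where $\beta>0$ depends only on $\delta$. Set $\varepsilon:=\min(1/200,\beta\eta/100)$.

*Step 2: an initial set of frequencies.* Let $T(X)$ be the compact set of $\tau\in[-1,1]$ such that, for each $j$, some twist with $q\le(\log X)^{1/125}$ and $|t|\le X^2$ satisfies $\mathbb D(g_{j,\tau},\psi;X)^2\le\varepsilon\log_2X$.

For $x\in\mathcal X\cap[X^{2/3},X]$, Theorem 2.1 and the Fejér kernel give
$$e^{-172\sqrt{\log_2X}}\ll Q_{\mathbb N}(x)\ll\int_{-1}^1\bigg|\frac1x\sum_{n\le x}e^{i\tau F(n)}\bigg|\,d\tau.$$
Average over these $x$ with respect to $dx/x$. Discard $n\ll x/\log X$ and split the rest of the sum into the ranges $(x/2^{k+1},x/2^k]$. By Lemma 4.1, the frequencies outside $T(X)$ contribute at most a fixed negative power of $\log X$. Hence $|T(X)|\ge(\log X)^{-o(1)}$. The same holds for $T(X')$.

Define
$$T:=\{T(X)-T(X)\}\cap\{T(X')-T(X')\}\subset[-2,2].$$
By averaging, some translate of $T(X')$ meets $T(X)$ in a set of measure at least $|T(X)||T(X')|/4$. The differences of that intersection lie in $T$. Therefore
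$$|T|\ge(\log X)^{-o(1)}.\tag{4.3}$$

For $\tau\in T$ and each $j$, there are twists $\psi,\psi'$ of moduli at most $\log X$, with $|t|\le2X^2$ and $|t'|\le2X'^2$, such that
$$\mathbb D(g_{j,\tau},\psi;X)\le2\sqrt{\varepsilon\log_2X},\qquad\mathbb D(g_{j,\tau},\psi';X')\le\kappa_0:=3\sqrt{\varepsilon\log_2X}.$$
Then $\mathbb D(\psi'\overline\psi,1;X)^2\le25\varepsilon\log_2X$. Lemma 4.2 shows that $|t'-t|<1$, so $|t'|\le3X^2$.

Say that a twist has *height at most $h$* if $q\le(\log X)^h$ and $|t|\le3hX^2$. For $\kappa>0$, let $B_r(\kappa,h)$ be the set of real $\tau$ such that, for each $j$, some twist of height at most $h$ satisfies $\mathbb D(g_{j,\tau},\psi;x_r)\le\kappa$. These sets are closed symmetric neighbourhoods of $0$. They increase with $r$, and
$$B_r(\kappa,h)+B_r(\kappa',h')\subset B_r(\kappa+\kappa',h+h').\tag{4.4}$$
We have just shown that $T\subset B_0(\kappa_0,1)$.

*Step 3: descent.* Put $b_r(h):=|B_r(K,h)\cap[-1,1]|$. We claim that, if $h\le\sqrt{\log X}$, $n=\lceil4\kappa^2/\eta\rceil$ and $r+n\le\rho$, then
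$$b_{r+n}(2h)\ge\frac{|B_r(\kappa,h)\cap[-2,2]|}{8R}.\tag{4.5}$$
It is essential that the loss does not depend on $\kappa$.

Let $S:=B_r(\kappa,h)\cap[-2,2]$. The $n$ ranges $(x_k^{1/u},x_k]$ with $r\le k<r+n$ are disjoint. For each $\tau\in S$ and each $j$, at most $\kappa^2/\eta$ of them contribute more than $\eta$ to the squared distance. Let $S_k$ be the closed set of $\tau\in S$ for which the inequality in (4.2) holds at $x=x_k$, for both $j$, with some twists of height at most $h$. Every $\tau\in S$ lies in at least $n/2$ of the $S_k$. So some $S_k$ has a subset $S'$ of diameter at most $1$ and of measure at least $|S|/8$.

Since $x_k\ge X^{20}$, these twists satisfy the size conditions of Lemma 4.4. Since also $x_{r+n}\le x_k^{1/u}$, any $R$ points of $S'$ include two whose difference lies in $B_{r+n}(K,2h)$. A maximal subset of $S'$ with no such pair thus has fewer than $R$ elements. It follows that $S'$ is covered by fewer than $R$ translates of $B_{r+n}(K,2h)\cap[-1,1]$, which proves (4.5).

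By the choice of $\varepsilon$, we have $r_0:=\lceil4\kappa_0^2/\eta\rceil\le\rho/2$. Thus (4.3) and (4.5) give
$$b_{r_0}(2)\ge(\log X)^{-o(1)}.\tag{4.6}$$

*Step 4: doubling.* Let $m:=48R$ and $n:=\lceil4m^2K^2/\eta\rceil$. Consider $B:=B_r(K,h)\cap[-1,1]$, and write $kB$ for its $k$-fold sumset.

Suppose that $mB$ does not contain $[-1,1]$. For $1\le k<m$, the compact set $kB\cap[-1,1]$ then has a boundary point relative to $[-1,1]$. As $B$ is a neighbourhood of $0$, we can choose
$$\tau_k\in[-1,1]\cap\big((k+1)B\smallsetminus kB\big).$$
The $m/3$ sets $\tau_k+B$ with $k=1,4,\dots,m-2$ lie in $mB\cap[-2,2]$. They are disjoint, for an intersection between those with indices $k$ and $k'\ge k+3$ would give $\tau_{k'}\in(k+3)B\subset k'B$. By (4.4) and (4.5),
$$b_{r+n}(2mh)\ge2b_r(h),$$
provided that $r+n\le\rho$ and $mh\le\sqrt{\log X}$.

Starting from $(r,h)=(r_0,2)$, these two conditions permit $\gg\log_2X$ iterations. So many doublings would contradict (4.6), because $b_r(h)\le2$. At some stage we must therefore have $[-1,1]\subset mB$. Consequently, for each $j$ and each $\tau\in[0,1]$, there is a twist $\psi_\tau=\chi_\tau n^{it(\tau)}$ of height at most $\sqrt{\log X}$ such that
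$$\mathbb D(g_{j,\tau},\psi_\tau;X)\le mK.\tag{4.7}$$
This bound is independent of $X$.

*Step 5: conclusion.* Fix $j$. For $\tau,\tau',\tau+\tau'\in[0,1]$, apply (4.7) and Lemma 4.2 to $\psi_\tau\psi_{\tau'}\overline{\psi_{\tau+\tau'}}$. We find that $\chi_\tau\chi_{\tau'}\overline{\chi_{\tau+\tau'}}$ is principal, and that
$$|t(\tau)+t(\tau')-t(\tau+\tau')|\le\zeta,\qquad\text{where }\zeta\ll1/\log X.$$
By induction, $\chi_{\tau/k}^k\overline{\chi_\tau}$ is principal for every $k\ge1$. Take $k$ divisible by the orders of the finitely many characters allowed by the height bound. This shows that $\chi_\tau$ is principal.

Let $c_X:=t(1)$, $E(\tau):=t(\tau)-c_X\tau$ and $E^*:=\sup_{[0,1]}|E|<\infty$. For $\tau\le1/2$, comparison with $2\tau$ gives $|E(\tau)|\le(E^*+\zeta)/2$. For $\tau>1/2$, we have $|E(\tau)|\le|E(1-\tau)|+\zeta$. Thus $E^*\le3\zeta$.

Removing a principal character at most doubles a squared distance. Hence (4.7) yields $\mathbb D(g_{j,\tau},n^{ic_X\tau};X)\ll1$ for $0\le\tau\le1$. Since $\int_0^1(1-\cos\tau v)\,d\tau\gg\min(1,v^2)$, integration gives
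$$\sum_{\ell\le X}\frac{\min\{1,(f_j(\ell)-c_X\log\ell)^2\}}\ell\ll1$$
along a sequence $X\to\infty$.

The numbers $c_X$ are bounded, since otherwise every finite part of $\sum1/\ell$ would obey the same bound. Any limit point $c_j$ of the $c_X$ satisfies (1.3). ∎

## 5. Proof of Theorem 1.4

We may assume that $|g_1|=|g_2|=1$. Indeed, choose independent random variables of modulus $1$ with means $g_j(\ell^\nu)$, extend them multiplicatively, and take expectations. We may also assume that $w$ is large, since $\sum_{n\le x}\Lambda_y(n)\ll x$ for $2\le y\le x$.

Suppose first that $H(z)\le w\le z$, and use the notation of Section 2. The condition $z\le z_x$ implies that $\log x\ge e^{130\xi}L$. For $y\in\{w,z\}$, Lemma 2.3 with $m=\lceil(\log H)^3\rceil$ gives
$$\frac1x\sum_{n\le x}\Lambda_y(n)2^{-\omega_{\mathcal P}(n+a_j)}=\prod_{\ell\in\mathcal P}\Big(1-\frac1{2(\ell-1)}\Big)+O(Le^{-m})\ll e^{-20\xi}.$$
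The integers outside $\mathcal G$ thus contribute $O(e^{-6\xi})$. By Proposition 2.4, the whole expression to be estimated is $O(e^{-6\xi})$.

In general, put $z_0:=z$ and $z_{i+1}:=\max\{w,H(z_i)\}$, stopping when $w$ is reached. Let $\xi_i:=\sqrt{\log_2z_i}$. As long as $z_{i+1}>w$, we have $\xi_{i+1}\le\sqrt{42\xi_i}\le\xi_i-1$. Applying the first case to each pair $(z_i,z_{i+1})$ and summing, we obtain the bound
$$\sum_{z_i>w}e^{-6\xi_i}\ll e^{-6\sqrt{\log_2w}}.\qquad∎$$
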